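\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\wh}{\widehat}
\newcommand{\sub}{\mathcal{R}}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\meas}{\operatorname{meas}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\begin{document}
\title{An exponential bound in the inverse Littlewood theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
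\begin{abstract}
Let $A$ be a set of $N$ integers with $\|\wh{1_A}\|_1\leq K\log N$. Bloom and Green showed that $A$ has a large subset with large additive energy. Alsalem then proved that, for fixed $K$ and $\delta$, the function $1_A$ is a signed sum of boundedly many arithmetic progressions outside $N^\delta$ points. We show that $\exp(O(K/\delta))$ progressions suffice whenever $K/\delta\leq(\log N)^c$, which is the optimal number, and that $\exp((K/\delta)^{O(1)})$ always suffice. We also show that every set with $\|\wh{1_A}\|_1\leq M$ is exactly a signed sum of $\exp(O(M^{1-c}))$ progressions.
\end{abstract}
\maketitle

\section{Introduction}
Given a finitely supported function $f$ on $\Z$, put $\wh f(\theta)=\sum_nf(n)e(-n\theta)$, where $e(x)=e^{2\pi ix}$, and
\[\|\wh f\|_1=\int_0^1|\wh f(\theta)|\,d\theta.\]
Konyagin \cite{Ko} and McGehee, Pigno and Smith \cite{MPS} settled a conjecture of Littlewood by proving that $\|\wh{1_A}\|_1\gg\log N$ for all sets $A$ of $N$ integers. The inverse problem, raised by Green \cite{Gr} and Petridis \cite{Pe}, is to describe the sets for which $\|\wh{1_A}\|_1\leq K\log N$.

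Let $E(B)$ count the solutions of $b_1+b_2=b_3+b_4$ in $B$, and put $\omega[B]=E(B)/|B|^3$. Bloom and Green \cite[Theorem 1.1]{BG} proved that such a set has a subset $A'$ with $|A'|\gg N^{1-\delta}$ and $\omega[A']\gg(\delta/K)^2$. They conjectured that $1_A$ is close to a \emph{signed sum} $\sum_{i\leq n}\pm1_{P_i}$ of $n=O_K(1)$ arithmetic progressions (repetitions are allowed). Alsalem \cite{Al1,Al2} has proved this, with an error of $N^\delta$ for any fixed $\delta>0$. His theorems are qualitative, and so they leave the following question.

\begin{question}
How many progressions are needed, and what happens if $K$ grows with $N$?
\end{question}

We determine the order of $\log n$, uniformly for $K$ up to a small power of $\log N$.

\begin{theorem}\label{th-set}
There is an absolute constant $c>0$ with the following property. Let $K\geq2$ and $\delta\in(0,1]$, and let $A$ be a set of $N$ integers with $\|\wh{1_A}\|_1\leq K\log N$. Then there is a signed sum $g$ of $n$ progressions, each with at most $N$ terms, such that $\|1_A-g\|_1\leq N^\delta$, where
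\[n\leq\exp(O(K/\delta))\quad\text{if }K/\delta\leq(\log N)^c,\]
and $n\leq\exp((K/\delta)^{O(1)})$ in all cases.
\end{theorem}

This is a special case of a statement about integer-valued functions.

\begin{theorem}\label{th-main}
There is an absolute constant $C$ with the following property. Let $K\geq2$ and $\log T\geq K^C$, and let $f:\Z\to\Z$ be finitely supported with $\|\wh f\|_1\leq K\log T$. Then there is a signed sum $g$ of at most $e^{CK}$ progressions, each with at most $\|f\|_1$ terms, such that $\|f-g\|_1\leq T$.
\end{theorem}

To deduce Theorem~\ref{th-set}, take $T=N^\delta$ and replace $K$ by $K/\delta$. This is permitted if $(K/\delta)^{C+1}\leq\log N$, and otherwise $N$ singletons will do.

Along the way we prove the following. When $K$ is at most a small power of $\delta\log N$, it improves both the size and the energy of the subset in the theorem of Bloom and Green.

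\begin{theorem}\label{th-dense}
Let $K\geq2$, and let $A$ be a set of $N$ integers with $\|\wh{1_A}\|_1\leq K\log N$. Then there is a progression $P$ with $|P|\geq\exp(-K^{O(1)})N$ and $|A\cap P|\geq0.99|P|$. In particular $\omega[A\cap P]\geq0.49$.
\end{theorem}

Here are two further consequences.

\begin{corollary}\label{cor-energy}
Under the same hypotheses, $\omega[A]\geq e^{-O(K)}$.
\end{corollary}
\begin{proof}
If $2K\leq(\log N)^c$, then Theorem~\ref{th-set} with $\delta=\frac12$ gives a progression $P$ with $|P|\leq N$ and $|A\cap P|\geq e^{-O(K)}N$. Now use $E(A)\geq|A\cap P|^4/2N$. Otherwise H\"older's inequality gives $\omega[A]\geq(K\log N)^{-2}\geq K^{-O(1)}$.
\end{proof}

\begin{corollary}\label{cor-exact}
There is an absolute constant $c>0$ such that every finitely supported $f:\Z\to\Z$ with $\|\wh f\|_1\leq M$, where $M\geq1$, is a signed sum of $\exp(O(M^{1-c}))$ progressions.
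\end{corollary}
\begin{proof}
We may assume that $M\geq2^{C+1}$. Apply Theorem~\ref{th-main} with $K=M^{1/(C+1)}$ and $\log T=K^C$, and write the error as a signed sum of at most $T$ singletons.
\end{proof}

\begin{remark}
The bound $\exp(O(K/\delta))$ is optimal in both parameters. Let $2\leq s\leq L$ and
\[A_0=\{x+3Ly:0\leq x<L,\ 0\leq y<s\}.\]
Splitting the circle into $3L$ equal arcs shows that $\|\wh{1_{A_0}}\|_1\ll\log L\log s$. Put $\psi(x)=1_{A_0}(x)-1_{A_0}(x+L)$, so that $\langle1_{A_0},\psi\rangle=sL$. For a progression $P$, each of the $s$ windows $3Ly+[-L,L)$ contributes at most $1$ to $|\langle1_P,\psi\rangle|$, unless it contains an end of $P$. Hence $|\langle1_P,\psi\rangle|\leq3L$. So at least $(s-1)/3$ progressions are needed to approximate $1_{A_0}$ with error $L$.

Now let $\delta\leq\frac13$ and let $K$ exceed a large constant, with $K/\delta\leq\delta\log N$. Take $L=\lceil N^\delta\rceil$ and $s=\lfloor e^{c'K/\delta}\rfloor$ with $c'$ small, and add a distant interval to make $N$ points in all. The resulting set satisfies $\|\wh{1_A}\|_1\leq K\log N$ and needs $\gg e^{c'K/\delta}$ progressions.
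\end{remark}

\subsection{Previous structural results}
The closest earlier work is as follows.
\begin{itemize}
\item Petridis \cite{Pe} and Hanson \cite{Ha} showed that sets with suitable multidimensional structure cannot have norm $O(\log N)$.
\item Bloom and Green \cite{BG} obtained their theorem by applying the test functions of \cite{MPS} to initial segments of $A$.
\item Alsalem proved Theorem~\ref{th-set} with $n=O_{K,\delta}(1)$ in \cite[Theorem 3.15]{Al1}, and extended it to integer-valued functions in \cite[Theorem 2.2]{Al2}. The same papers establish the strong Littlewood conjecture.
\item On a finite abelian group, an integer-valued function with algebra norm $M$ is a signed sum of $O_M(1)$ cosets, by Green and Sanders \cite{GS}. Sanders \cite{Sa} obtained the bound $\exp(M^{4+o(1)})$.
\end{itemize}

\subsection{The method}
Sections~\ref{sec-split} and~\ref{sec-prog} give a decomposition into $\exp(K^{O(1)})$ progressions. Several ingredients here come from Alsalem's work: the function $\Phi$, the use of an outer function to predict $f$ from its past, the covering in Lemma~\ref{lem-cover}, and the sumset argument in Lemma~\ref{lem-oned}. Lemma~\ref{lem-classes} adapts the continuity argument of \cite{GS}, which uses the regular Bohr sets of Bourgain \cite{Bo}. The new step is a recursion that splits $f$ into almost invariant \emph{integer-valued} functions, which can then be treated one at a time.

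Sections~\ref{sec-per} and~\ref{sec-count} reduce the number of progressions to $e^{O(K)}$. We model their endpoints by a function on a cyclic group with algebra norm $O(K)$. We then need the idempotent theorem for cyclic groups with an exponential bound, and we prove it.

\subsection*{Notation}
Implied constants are absolute. Since $K\geq2$, the expression $K^{O(1)}$ absorbs constant factors. We write $\delta_y$ for the unit mass at $y$, $\Delta_yg(n)=g(n)-g(n-y)$, and $\|x\|$ for the distance from $x$ to $\Z$. We often use that $|g|\leq g^2$ for integer-valued $g$.

In Sections~\ref{sec-split}, \ref{sec-prog} and~\ref{sec-count}, $f$, $K$ and $T$ are as in Theorem~\ref{th-main}. The constant $C$ is chosen last, so every quantity $\exp(K^{O(1)})$ that occurs is at most $T^{1/1000}$.

\section{Splitting into almost invariant functions}\label{sec-split}

This section is devoted to the following statement.

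\begin{proposition}\label{prop-split}
There are $t\in[T^{1/10},T^{1/5}]$ and $k\leq K^{O(1)}$, and integer-valued functions $f_0,\dots,f_k$ vanishing on a left half-line, such that $f=f_0+\dots+f_k$ and $\|f_0\|_1\leq t$. Moreover, for each $j\geq1$ there is a finite symmetric set $B_j\ni0$ with $|B_j|\geq\exp(-K^{O(1)})t$ and
\[\|\Delta_yf_j\|_1\leq t\qquad(y\in B_j).\]
\end{proposition}

\subsection{Choosing a scale}
Following \cite{Al1}, put $\Phi(s)=\int_0^1\log(1+|\wh f|^2/s^2)\,d\theta$. Then $\int_0^\infty\Phi(s)\,ds=\pi\|\wh f\|_1$, and
\begin{equation}\label{eq-phi}
\meas\{|\wh f|>s\}\leq2\Phi(s),\qquad\int_0^1\min(|\wh f|,s)^2\,d\theta\leq2s^2\Phi(s).
\end{equation}
Suppose that $\Phi(s)\leq1$. The outer function with squared modulus $e^{\Phi(s)}(1+|\wh f|^2/s^2)^{-1}$ supplies a real $u\in\ell^2(\Z)$, supported on $\Z_{\geq0}$, with
\[u(0)=1,\qquad\|u-\delta_0\|_2^2\leq e^{\Phi(s)}-1\leq2\Phi(s),\qquad|\wh u\wh f|\leq2\min(|\wh f|,s).\]
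Write $\|g\|_{<m}$ and $\|g\|_{\leq m}$ for the $\ell^2$ norms of $g$ on the corresponding half-lines. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq-predict}
|u*g(n)-g(n)|\leq(2\Phi(s))^{1/2}\|g\|_{<m}\qquad(n\leq m).
\end{equation}

We fix four parameters, in this order:
\begin{itemize}
\item a large absolute constant $C_0$;
\item the bound $k_0=K^{O(1)}$ of Lemma~\ref{lem-cover} below;
\item $\varepsilon=K^{-C_1}$, with $C_1$ large in terms of $C_0$ and the exponents in that lemma;
\item $R=100^{k_0}K/\varepsilon$.
\end{itemize}
Averaging over $\log t$ gives $t\in[T^{1/10},T^{1/5}]$ such that
\begin{equation}\label{eq-scale}
s\Phi(s)\leq200K\ \text{ for }s\in\Big\{\frac t{C_0K},\,C_0Kt,\,\frac tR,\,Rt\Big\},\qquad\int_{t/R}^{Rt}\Phi(s)\,ds\leq400K\log R.
\end{equation}
The constants here do not depend on $C_0$ or $R$, so the choices are not circular.

Let $u_1$ and $u_2$ be the functions $u$ for $s=C_0Kt$ and $s=Rt$, and put $W_i=u_i*f$. Split $W_2=w+w'$, where $\wh w=\wh{W_2}1_{|\wh f|>t/R}$. By \eqref{eq-phi} and \eqref{eq-scale},
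\begin{equation}\label{eq-W}
\|W_1\|_2^2\ll C_0K^2t,\quad\|W_2\|_2^2\ll KRt,\quad\|w'\|_2^2\ll\frac{Kt}R,\quad\|\wh w\|_1\ll K\log R.
\end{equation}

\subsection{Finding the almost periods}
\begin{lemma}\label{lem-cover}
There are at most $k_0=K^{O(1)}$ finite sets $V_l$, and symmetric generalised progressions $Q_l$ of rank $K^{O(1)}$, with
\[|Q_l|\geq\exp(-K^{O(1)})t,\qquad|V_l+Q_l|\leq K^{O(1)}t,\]
such that $|W_1|\leq\frac18+r$ outside $\bigcup V_l$, for some function $r\geq0$ with $\|r\|_2^2\leq4000t/C_0$. The exponents depend only on $C_0$.
\end{lemma}
\begin{proof}
Define $w_1$ by $\wh{w_1}=\wh{W_1}1_{|\wh f|>t/C_0K}$. Then $\|W_1-w_1\|_2^2\leq1600t/C_0$. Also $|\wh{w_1}|\leq K^{O(1)}t$, and $\wh{w_1}$ is supported on a set of measure $K^{O(1)}/t$. Therefore $\|w_1\|_\infty\leq K^{O(1)}$ and $\|\wh{w_1}\|_{4/3}^4\leq K^{O(1)}t$, and the set $U=\{|w_1|\geq\frac18\}$ has size at most $K^{O(1)}t$.

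Suppose that $U'\subseteq U$ and $\sum_{U'}w_1^2>t/C_0$. Then $|U'|\geq K^{-O(1)}t$, and H\"older's inequality gives
\[|U'|/8\leq\langle w_1,1_{U'}\operatorname{sgn}w_1\rangle\leq\|\wh{w_1}\|_{4/3}E(U')^{1/4}.\]
So $\omega[U']\geq K^{-O(1)}$. By the Balog--Szemer\'edi--Gowers theorem \cite[Theorem 2.31]{TV}, there is $V\subseteq U'$ with $|V|\geq K^{-O(1)}t$ and $|V+V|\leq K^{O(1)}|V|$. Remove such sets from $U$ until the remainder $U'$ satisfies $\sum_{U'}w_1^2\leq t/C_0$, and take $r=|W_1-w_1|+|w_1|1_{U'}$.

Chang \cite{Ch} proved that if $|V+V|\leq D|V|$, with $D\geq2$, then $2V-2V$ contains a generalised progression of rank $D^{O(1)}$ and size at least $\exp(-D^{O(1)})|V|$. Let $Q_l$ be the difference set of this progression for $V=V_l$. Pl\"unnecke's inequality bounds $|V_l+Q_l|$.
\end{proof}

\begin{lemma}\label{lem-classes}
The indices $l$ can be partitioned into classes $I_1,\dots,I_k$, and symmetric sets $0\in B_j\subseteq\bigcap_{l\in I_j}Q_l$ with $|B_j|\geq\exp(-K^{O(1)})t$ can be chosen, so that the uniform measures $\mu_j$ on $B_j$ satisfy, pointwise,
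\begin{enumerate}
\item $\mu_j*|\Delta_yw|^2\leq\varepsilon$ for all $y\in B_j$;
\item $\mu_i*\mu_j\leq1/R^2t$ for $i\neq j$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $Q_l(\rho)$ be $Q_l$ with its side lengths multiplied by $\rho$. For a set $I$ of indices and a finite set $\Theta\subset\R/\Z$, put
\[B(I,\Theta,\rho)=\Big\{x\in\bigcap_{l\in I}Q_l(\rho):\|\theta x\|\leq\rho\text{ for all }\theta\in\Theta\Big\}.\]
Let $D$ be $|\Theta|$ plus the sum of the ranks. For $\rho\leq1$, the pigeonhole principle gives
\begin{equation}\label{eq-balls}
|B(I,\Theta,\rho)|\geq(\rho/10)^D|B(I,\emptyset,1)|,\qquad|B(I,\Theta,\rho)|\leq10^D|B(I,\Theta,\rho/2)|.
\end{equation}

We first attach to each $I$ a set satisfying (1). Let $\lambda$ be the measure $|\wh w|\,d\theta$, whose mass $M$ is at most $K^{O(1)}$. Put $\eta=\varepsilon/10(1+M)^2$ and $\gamma=\eta^2/10$, and begin with $\Theta=\emptyset$ and $\rho=\frac12$.

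By \eqref{eq-balls} there are $\rho'\in[\rho/2,\rho]$ and $\kappa$, with $\gamma\rho/D\ll\kappa\leq\gamma\rho$, such that $B=B(I,\Theta,\rho')$ satisfies $|B(I,\Theta,\rho'+\kappa)|\leq(1+\gamma)|B|$. If $\mu$ is uniform on $B$, it follows that
\[|1-e(y\theta)|\,|\wh\mu(\theta)|\leq2\gamma\qquad(y\in B(I,\Theta,\kappa)).\]
Let $\Gamma(B)$ be the set of $\theta$ with $|1-e(y\theta)|\leq\eta$ for all $y\in B$. Suppose that for some $\theta_0$ we have
\begin{equation}\label{eq-heavy}
\lambda\{\theta\notin\Gamma(B):|\wh\mu(\theta-\theta_0)|\geq\eta\}>\eta.
\end{equation}
Then we start again with $(\Theta\cup\{\theta_0\},\kappa)$ in place of $(\Theta,\rho)$. The next set $B'$ lies in $B$, and $\Gamma(B')$ contains the set in \eqref{eq-heavy}, because $2\gamma/\eta+2\pi\kappa\leq\eta$. So the process stops within $M/\eta$ steps. At that point $|B|\geq\exp(-K^{O(1)})|B(I,\emptyset,1)|$, and for $y\in B$ we have
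\begin{align*}
\mu*|\Delta_yw|^2&\leq\iint|1-e(y\theta)|\,|1-e(y\theta')|\,|\wh\mu(\theta-\theta')|\,d\lambda(\theta)\,d\lambda(\theta')\\
&\leq6\eta M^2+4\eta M\leq\varepsilon.
\end{align*}

Now start with the partition into singletons, and merge two classes whenever their sets violate (2). In that case $|B_i\cap(x-B_j)|>|B_i||B_j|/R^2t$ for some $x$. All differences of this intersection lie in $B(I_i\cup I_j,\emptyset,1)$. Hence $L(I)=t/|B(I,\emptyset,1)|$ satisfies
\[L(I_i\cup I_j)\leq\exp(K^{O(1)})L(I_i)L(I_j).\]
There are at most $k_0$ merges, so $L(I_j)\leq\exp(K^{O(1)})$ at the end.
\end{proof}

\subsection{The recursion}
\begin{proof}[Proof of Proposition~\ref{prop-split}]
Let $\nu_j$ be the uniform measure on the set $B_j^+$ of positive elements of $B_j$, so that $\nu_j\leq3\mu_j$. Let all the $f_j$ vanish to the left of the support of $f$. Then define, from left to right,
\begin{gather*}
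f_j(n)=\text{a nearest integer to }\nu_j*\phi_j(n)\qquad(1\leq j\leq k),\\
f_0=f-\sum_{j\geq1}f_j,\qquad\phi_j=f_0+f_j.
\end{gather*}
This makes sense because $\nu_j*\phi_j(n)$ involves only points to the left of $n$. We prove by induction on $m$ that
\begin{equation}\label{eq-ind}
\|f_0\|_{\leq m}^2\leq t,\qquad\|\Delta_yf_j\|_{\leq m}^2\leq t\qquad(y\in B_j^+,\ 1\leq j\leq k),
\end{equation}
which suffices. Assume these bounds with $\|\cdot\|_{<m}$ in place of $\|\cdot\|_{\leq m}$. In particular $\|\Delta_y\phi_j\|_{<m}\leq3\sqrt t$.

We start with two pointwise inequalities, in which $\E_z$ denotes an average over $z\in B_j^+$. As $\phi_j(n)$ is an integer, it is no closer to $\nu_j*\phi_j(n)$ than $f_j(n)$ is. Thus
\begin{equation}\label{eq-f0}
f_0^2\leq4|\phi_j-\nu_j*\phi_j|^2\leq4\E_z|\Delta_z\phi_j|^2.
\end{equation}
For the same reason, $|f_j-\nu_j*\phi_j|^2(n)$ is at most the variance of $\phi_j(n-z)$. The identity
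\[\phi_j(n-z)-\phi_j(n-z')=\Delta_{z'}\phi_j(n-z)-\Delta_z\phi_j(n-z')\]
bounds this variance by $2\nu_j*\E_z|\Delta_z\phi_j|^2(n)$. Hence
\begin{equation}\label{eq-fj}
|\Delta_yf_j|^2\leq6\,\nu_j*G_{j,y},\qquad\text{where }G_{j,y}=|\Delta_y\phi_j|^2+(\delta_0+\delta_y)*\E_z|\Delta_z\phi_j|^2.
\end{equation}

Define the seminorm $[g]_j$ by $[g]_j^2=\|\mu_j*(|g|^21_{\leq m})\|_\infty$. It is not increased by convolution with a probability measure on $\Z_{\geq0}$. Let $\nu_S$ be the convolution of the $\nu_i$ with $i\in S$. Lemma~\ref{lem-classes}(2) gives
\begin{equation}\label{eq-indep}
[\nu_S*g]_j\ll\frac{\|g\|_{<m}}{R\sqrt t}\quad(S\neq\emptyset,\ j\notin S),\qquad\|\nu_S\|_2\ll\frac1{R\sqrt t}\quad(|S|\geq2).
\end{equation}
Since $\sum_{n<m}G_{i,z}(n)\ll t$, the same lemma and \eqref{eq-fj} give
\begin{equation}\label{eq-cross}
[\Delta_zf_i]_j\ll1/R\qquad(i\neq j,\ z\in B_i^+).
\end{equation}
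Finally, let $v$ be the convolution of all the $\delta_0-\nu_i$. Let $v_j$ and $v_{ij}$ be the same convolution with the indicated factors omitted.

\emph{Step 1: the bound for $f_j$.} Let $y\in B_j^+$, and put
\[g=\Delta_yv_j*f=v_j*\Delta_y\phi_j+\sum_{i\neq j}\Delta_yv_{ij}*(\delta_0-\nu_i)*f_i.\]
Note that $(\delta_0-\nu_i)*f_i$ is an average of functions $\Delta_zf_i$. The inductive hypothesis therefore gives $\|g\|_{<m}\ll k2^k\sqrt t$. We now have four estimates:
\begin{align*}
[\Delta_y\phi_j-g]_j&\ll k2^k/R&&\text{by \eqref{eq-indep} and \eqref{eq-cross}},\\
[g-\Delta_yv_j*W_2]_j&\ll k2^k(K/R)^{1/2}&&\text{by \eqref{eq-predict} and \eqref{eq-scale}},\\
[\Delta_yv_j*W_2-\Delta_yW_2]_j&\ll2^k(K/R)^{1/2}&&\text{by \eqref{eq-indep} and \eqref{eq-W}},\\
[\Delta_yw]_j&\leq\varepsilon^{1/2}&&\text{by Lemma~\ref{lem-classes}(1)}.
\end{align*}
By the choice of $R$, they give $[\Delta_y\phi_j-\Delta_yw']_j^2\ll\varepsilon$.

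Put $t'=Kt/R=100^{-k_0}\varepsilon t$. Call a non-negative function \emph{$j$-thin} if it has the form $\alpha+\beta$ with $\alpha,\beta\geq0$, where $\mu_j*\alpha\ll\varepsilon$ everywhere and $\sum\beta\ll t'$. As $\|w'\|_2^2\ll t'$, we have shown that $|\Delta_y\phi_j|^21_{\leq m}$ is $j$-thin, uniformly in $y$. Hence so are $G_{j,y}1_{\leq m}$ and, by \eqref{eq-f0}, $f_0^21_{\leq m}$.

By \eqref{eq-fj}, on $n\leq m$ we have $|\Delta_yf_j|^2\leq O(\varepsilon)+\beta'$ with $\beta'\geq0$ and $\sum\beta'\ll t'$. The left side is an integer, so it is at most $2\beta'$. Therefore
\begin{equation}\label{eq-better}
\|\Delta_yf_j\|_{\leq m}^2\ll t',
\end{equation}
which gives the second bound in \eqref{eq-ind}.

\emph{Step 2: $f_0$ is close to $h=v*f$.} We have
\[h-f_0=\sum_{S\neq\emptyset}(-1)^{|S|}\nu_S*f_0+\sum_jv_j*(\delta_0-\nu_j)*f_j.\]
The last sum has norm $O(\sqrt{\varepsilon t})$ on $n\leq m$, by \eqref{eq-better}. So does the sum of the terms with $|S|\geq2$, by \eqref{eq-indep} and the bound $\sum_{n<m}|f_0(n)|\leq t$.

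For $S=\{j\}$, use thinness to write $\nu_j*(f_0^21_{<m})=a+b$ with $a,b\geq0$, where $a\ll\varepsilon$, $\sum a\leq t$ and $\sum b\ll t'$. On $n\leq m$, both $|\nu_j*f_0|$ and its square are at most $a+b$. So the square is $O(a^2+b)$, and its sum is $O(\varepsilon t)$. Altogether
\begin{equation}\label{eq-h}
\|h-f_0\|_{\leq m}^2\ll k_0^2\varepsilon t.
\end{equation}

\emph{Step 3: the bound for $f_0$.} By \eqref{eq-h}, $\|h\|_{<m}\leq2\sqrt t$. As $C_0$ is large, \eqref{eq-predict} gives $|h-v*W_1|\leq\frac18$ on $n\leq m$. By \eqref{eq-indep} and \eqref{eq-W}, the terms $\nu_S*W_1$ with $|S|\geq2$ contribute at most $\frac18$ to $v*W_1$ at any point.

Let $X_j=\{|\nu_j*W_1|>1/8k\}$. If $n\leq m$ lies in none of the sets $V_l$ and $X_j$, then Lemma~\ref{lem-cover} gives
\[|f_0(n)|\leq|f_0(n)-h(n)|+r(n)+\tfrac12.\]
Since $f_0(n)$ is an integer, $|f_0(n)|\leq2|f_0(n)-h(n)|+2r(n)$. These points therefore contribute $O(k_0^2\varepsilon t+t/C_0)$ to $\|f_0\|_{\leq m}^2$.

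For the other points, write $f_0^21_{\leq m}=\alpha_j+\beta_j$ as in the definition of $j$-thinness. If $l\in I_j$, then
\[\sum_{V_l}\alpha_j\leq\sum_{V_l+B_j}\mu_j*\alpha_j\ll\varepsilon|V_l+Q_l|.\]
On $X_j$ we have $1\ll k^2\mu_j*W_1^2$, and so
\[\sum_{X_j}\alpha_j\ll k^2\langle\mu_j*\alpha_j,W_1^2\rangle\ll k^2\varepsilon\|W_1\|_2^2.\]
The functions $\beta_j$ contribute $O(k_0t')$ in all. Thus $\|f_0\|_{\leq m}^2\ll t/C_0+K^{O(1)}\varepsilon t$, with an exponent independent of $\varepsilon$. Our choice of $C_0$ and $\varepsilon$ makes this at most $t$.
\end{proof}

\section{From almost invariance to progressions}\label{sec-prog}

The next lemma shows that an almost invariant function is either small or essentially one-dimensional. Compare \cite[Lemma 2.19]{Al1}.

\begin{lemma}\label{lem-oned}
Let $t,L\geq1$, and let $B\ni0$ be a finite symmetric set with $|B|\geq\max(3,t/L)$. Suppose that $\phi:\Z\to\Z$ vanishes on a left half-line, and that $\|\Delta_y\phi\|_1\leq t$ for all $y\in B$. Then there are $d\geq1$ and $g:\Z\to\Z$, vanishing on a left half-line, with $\|\Delta_dg\|_1\ll L$ and $\|\phi-g\|_1\ll Lt$.
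\end{lemma}
\begin{proof}
Let $d=\gcd B$, $B'=B/d$ and $l=\max B'$, so that $l\geq|B|/3$. The image $\bar B$ of $B'$ generates $\Z/l\Z$ and has at least $|B|/3$ elements. The translates of $\bar B$ by every third vertex of a geodesic in its Cayley graph are disjoint. Hence the $h$-fold sumset has size at least $\min(l,h|B|/9)$. Adding multiples of $l$, we find that
\begin{equation}\label{eq-growth}
|2hB|\geq h\min(l,h|B|/9).
\end{equation}

We claim that $l\leq8t$ or $\|\phi\|_1\ll Lt$. If $\phi$ has infinite support, then it is eventually $d$-periodic and is eventually a non-zero constant on some class modulo $d$. Summing $\Delta_{ld}\phi$ over that class gives $l\leq t$.

Otherwise put $h=\lfloor\|\phi\|_1/2t\rfloor$, which we may assume is positive. For $z\in2hB$ we have $\|\Delta_z\phi\|_1\leq\|\phi\|_1$, and so
\[\sum_n\min(|\phi(n)|,|\phi(n-z)|)\geq\tfrac12\|\phi\|_1.\]
The sum of the left side over all $z\in\Z$ is at most $\|\phi\|_1^2$. Thus $|2hB|\leq2\|\phi\|_1\leq8ht$, and \eqref{eq-growth} proves the claim.

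If $\|\phi\|_1\ll Lt$, take $g=0$. If $l\leq8t$, then $O(L)$ copies of $\bar B$ fill $\Z/l\Z$. So every integer $z$ with $|z|\leq l$ is a sum of $O(L)$ elements of $B'$, and $\|\Delta_{zd}\phi\|_1\ll Lt$. Cut each class modulo $d$ into blocks of $l$ consecutive terms. Choose $i\in\{1,\dots,l\}$ at random, and on each block let $g$ equal the value of $\phi$ at the $i$th term. Then
\[\E\|\phi-g\|_1\leq\frac1l\sum_{|z|<l}\|\Delta_{zd}\phi\|_1\ll Lt,\qquad\E\|\Delta_dg\|_1=\frac1l\|\Delta_{ld}\phi\|_1\ll L.\]
Markov's inequality gives a suitable $i$.
\end{proof}

\begin{proposition}\label{prop-weak}
There is a decomposition $f=g_0+g_1+\dots+g_k$ into finitely supported integer-valued functions, with $k\leq K^{O(1)}$ and $\|g_0\|_1\leq T^{1/4}$. There are also positive integers $d_j$ and $J_j\leq J$, where $8\leq J\leq\exp(K^{O(1)})$, such that the following hold, with all indices ranging over $1,\dots,k$.
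\begin{enumerate}
\item $\|\Delta_{d_j}g_j\|_1\leq J_j$.
\item $\max(d_i/J_i,d_j/J_j)\geq1000k^3\gcd(d_i,d_j)$ for $i\neq j$.
\item The sum $\Sigma=\sum_j\|g_j\|_1$ satisfies
\[\Sigma\leq2(\|f\|_1+T^{1/4}),\qquad\sum_{i\neq j}\|g_ig_j\|_1\leq\frac\Sigma{1000}+T^{1/4}.\]
\end{enumerate}
\end{proposition}
\begin{proof}
Apply Lemma~\ref{lem-oned} to the functions $f_j$ of Proposition~\ref{prop-split}. This gives (1) and $\|g_0\|_1\leq\frac12T^{1/4}$, although the $g_j$ are so far known only to vanish on a left half-line.

If (2) fails for some pair, replace $g_i$ and $g_j$ by $g_i+g_j$, with difference $d=\operatorname{lcm}(d_i,d_j)$. Then
\[\|\Delta_d(g_i+g_j)\|_1\leq J_id/d_i+J_jd/d_j\leq2000k^3J_iJ_j.\]
Each merge multiplies $\prod J_j$ by at most $K^{O(1)}$. So we reach (2) with $J\leq\exp(K^{O(1)})$.

For (3), first restrict all sums to $n\leq X$. A \emph{run} of $g_i$ is a maximal progression of difference $d_i$ on which $g_i$ is a non-zero constant. There are at most $J_i$ runs, and $|g_i|\leq J_i$. Suppose that the maximum in (2) is $d_j/J_j$. The suprema of $|g_j|$ on the classes modulo $d_j$ sum to at most $J_j$, and a run of length $l$ meets each class in at most $l\gcd(d_i,d_j)/d_j+1$ points. So $|g_j|$ has sum at most $l/1000k^3+J$ on that run. It follows that
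\[\sum_{i\neq j}\|g_ig_j\|_1\leq\Sigma/1000+k^2J^3.\]
Also $\sum_j|g_j|\leq|f-g_0|+\sum_{i\neq j}|g_ig_j|$ pointwise, by integrality. Together these give (3) uniformly in $X$. In particular the $g_j$ have finite support.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-dense}]
If $\log N<K^C$, take a singleton. Otherwise apply Proposition~\ref{prop-weak} with $f=1_A$ and $T=N$. There are at most $kJ$ runs in all, and their total length is at least $N-N^{1/4}$. So the runs of length at least $N/10kJ$ have total length at least $0.8N$.

Call a point of a run of $g_j$ bad if $g_i$ is non-zero there for some $i\neq j$, including $i=0$. All other points of the run lie in $A$. By (3), the runs contain at most $0.004N$ bad points in total, counted with multiplicity. Hence some long run $P$ has $|A\cap P|\geq0.99|P|$. The last assertion follows from $E(A\cap P)\geq|A\cap P|^4/2|P|$.
\end{proof}

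\section{Periodic functions}\label{sec-per}

In this section functions are defined on $G=\Z/q\Z$, and $\E$ denotes the mean over $G$. Write $f(x)=\sum_{\zeta^q=1}c_f(\zeta)\zeta^x$ and $\|f\|_A=\sum|c_f(\zeta)|$. The \emph{spectrum} of $f$ is the support of $c_f$. Its size, denoted $\rk f$, is the rank of the matrix $(f(x-y))$. A non-zero integer-valued function has $\|f\|_A\geq1$.

\begin{theorem}\label{th-cyclic}
Let $M\geq2$, and let $f:G\to\Z$ satisfy $\|f\|_A\leq M$. Then $f=g_1+\dots+g_j$ with $j\ll M\log M$, where each $g_i$ is integer-valued, has a period $n_i\mid q$, and satisfies $n_i\E|g_i|\leq e^{O(M)}$.
\end{theorem}

The first lemma splits $f$ at any scale where it has little Fourier mass.

\begin{lemma}\label{lem-rank}
There is an absolute constant $\gamma>0$ with the following property. Suppose that $f:G\to\Z$, that $k$ is a positive integer, and that
\[\Psi(k):=\sum_\zeta\log(1+4k^2|c_f(\zeta)|^2)\leq\gamma k.\]
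Then $f=L+s$ with $L$ and $s$ integer-valued, $\rk L\leq k/10$ and $\E|s|\leq1/10k$.
\end{lemma}
\begin{proof}
Put $F(x,y)=f(x-y)$ and $\sigma=\sqrt\gamma$. Let $r(i,j)$ be the expected rank of the matrix obtained from $F$ by sampling $i$ rows and $j$ columns independently and uniformly.

\emph{Step 1: random submatrices have small rank.} A $2k\times2k$ sample has the form $H=U\operatorname{diag}(c_f)V^*$, where $U$ and $V$ are independent and $U^*U$ and $V^*V$ have mean $2kI$. We use the concavity of $\log\det$ twice, with the identity $\det(I+XY)=\det(I+YX)$ in between. This shows that the mean of $\log\det(I+HH^*)$ is at most $\Psi(k)$.

If $H$ has rank $l$, it has a non-singular integer $l\times l$ submatrix. The singular values $\tau_i$ of this submatrix have product at least $1$, so $\det(I+HH^*)\geq\prod(1+\tau_i^2)\geq2^l$. Hence $r(2k,2k)\leq2\gamma k$.

\emph{Step 2: a low rank approximation to $F$.} The function $r$ is increasing and concave in each variable. The quantity $\pi(j)=r(k+1,j)-r(k,j)$ is the probability that a new row is independent of $k$ earlier rows on $j$ columns. It increases with $j$, and $\pi(2k)\leq2\gamma$. Choose $j\in[k,2k)$ with $\pi(j+1)-\pi(j)\leq2\gamma/k$. By concavity we also have $r(k,j+1)-r(k,j)\leq2\gamma$.

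Sample $k$ rows $\mathbf x$ and $j$ columns $\mathbf y$. Let $X$ be the set of $x$ for which $F(x,\mathbf y)$ lies in the row space of $F(\mathbf x,\mathbf y)$. Let $Y$ be the set of $y$ for which $F(\mathbf x,y)$ lies in its column space. Using the pseudoinverse, define the rational matrix
\[D(x,y)=F(x,\mathbf y)F(\mathbf x,\mathbf y)^+F(\mathbf x,y).\]
Suppose that $x\in X$, $y\in Y$ and $D(x,y)\neq F(x,y)$. Then row $x$ depends on the rows $\mathbf x$ before column $y$ is added, but not afterwards. This event has probability at most $2\gamma/k$.

By Markov's inequality we may fix the sample and discard $O(\sigma q)$ elements of $X$ so that the following hold. The sets $X$ and $Y$ have density $1-O(\sigma)$, the matrix $D$ has rank $O(\gamma k)$, and for each $x\in X$ there are at most $\sigma q/k$ elements $y\in Y$ with $D(x,y)\neq F(x,y)$.

\emph{Step 3: translation invariance.} For $g\in G$, consider the matrix $D(x,y)-D(x+g,y+g)$ with $x\in X\cap(X-g)$ and $y\in Y\cap(Y-g)$. It has rank $O(\gamma k)$, and each row has at most $2\sigma q/k$ non-zero entries. Choosing a basis among the rows shows that only $O(\sigma q)$ columns are non-zero. So there is a set $Y_g$ of density $1-O(\sigma)$ such that
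\[D(x,y)=D(x+g,y+g)\qquad(x\in X\cap(X-g),\ y\in Y_g).\]
It follows that, for \emph{every} $z$, two independent samples of $D(y+z,y)$ agree with probability $1-O(\sigma)$. Hence some rational value $L(z)$ is taken with probability $1-O(\sigma)$.

Let $Y'$ consist of those $y\in Y$ that lie in at least half of the sets $Y_g$. It has density $1-O(\sigma)$. Given $x\in X$ and $y\in Y'$, some $g$ satisfies $y\in Y_g$, $x+g\in X$ and $D(x+g,y+g)=L(x-y)$. Therefore $D(x,y)=L(x-y)$ on $X\times Y'$.

Consider the matrix $(\zeta^x)$, with $x\in G$ and $\zeta$ in the spectrum of $L$. Every translate of a basis of rows is again a basis, so its restriction to a set of rows of density $\rho$ has rank at least $\rho\rk L$. By Sylvester's rank inequality, $(L(x-y))$ has rank at least $(1-O(\sigma))\rk L$ on $X\times Y'$. Thus $\rk L\ll\gamma k$.

Each $z$ has at least $q/2$ representations $x-y$ with $(x,y)\in X\times Y'$. So the support of $s=f-L$ has density at most $2\sigma/k$.

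\emph{Step 4: integrality and size.} Suppose that a prime $p$ divides the least common denominator $\lambda$ of the values of $L$. Modulo $p$, the function $\lambda L\equiv-\lambda s$ is non-zero, and its support has density at most $2\sigma/k$. A greedy choice then gives at least $k/2\sigma$ translates of it that are linearly independent modulo $p$. This contradicts $\rk L\ll\gamma k$. Hence $L$ and $s$ are integer-valued.

Finally we argue as in the uncertainty principle of Donoho and Stark \cite{DS}. Let $\Gamma$ be the union of the spectrum of $L$ and the set $\{|c_f|>1/k\}$, so that $|\Gamma|\ll\gamma k$. Outside $\Gamma$ we have $c_s=c_f$, and the sum of $|c_f|^2$ there is $O(\gamma/k)$. On the other hand,
\[\sum_\Gamma|c_s|^2\leq|\Gamma|(\E|s|)^2\leq|\Gamma|\frac{2\sigma}k\E s^2\leq\tfrac12\E s^2.\]
So $\E|s|\leq\E s^2\ll\gamma/k$. The lemma follows on taking $\gamma$ small.
\end{proof}

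We next need integer-valued substitutes for averaging over a subgroup. Describe $x\in G$ by the base $p$ digits of $x\bmod p^{v_p(q)}$, for all primes $p\mid q$. For $n\mid q$, the residue $x\bmod n$ corresponds to the lowest $v_p(n)$ digits at each $p$. Fix $z\in G$, and let $\sub_nf(x)$ be the value of $f$ at the point that takes these digits from $x$ and all others from $z$.

The operator $\sub_n$ is a projection onto the functions of period $n$. It preserves integrality, and $\sub_n\sub_{n'}=\sub_{\gcd(n,n')}$. If $z$ is uniformly random and $f$ is integer-valued, then
\begin{equation}\label{eq-subst}
\E_z\E|\sub_nf|=\E|f|,\qquad\mathbb P_z(\sub_nf\neq0)\leq n\E|f|.
\end{equation}

\begin{lemma}\label{lem-periods}
Let $L:G\to\Z$ be non-zero. Among the orders of the roots of unity in its spectrum, let $n_1,\dots,n_j$ be those that are maximal under divisibility. Then
\[j\ll\|L\|_A\log(2\|L\|_A),\qquad n_i\ll\rk L\cdot\log(2j)\log(2+n_i\E|L|).\]
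\end{lemma}
\begin{proof}
Fix $i$ and put $n=n_i$. For each $i'\neq i$ choose a prime $p$ with $v_p(n)>v_p(n_{i'})$, and let $\Pi$ be the set of these primes. Write $n=ab$, where $a$ is the part of $n$ composed of primes in $\Pi$. Let $\Omega_i$ be the set of $n$th roots of unity whose order is divisible by $a$. It contains no $n_{i'}$th root of unity for $i'\neq i$, so the sets $\Omega_i$ are disjoint.

Choose $z$ so that $g=\sub_nL$ has $\E|g|\leq\E|L|$. The function $L$ is a sum of complex functions of periods $n_1,\dots,n_j$, and $\sub_n$ preserves each of these periods and fixes the $i$th summand. Hence $c_g=c_L$ on $\Omega_i$. By Galois conjugation, $c_g$ is non-zero at every primitive $n$th root of unity.

View $g$ as a function on $\Z/a\Z\times\Z/b\Z$. Some slice $g(\cdot,x)$ has non-zero coefficients at the primitive $a$th roots of unity. After multiplication by $a$, these coefficients are conjugate algebraic integers, so their product has modulus at least $1$. The inequality of arithmetic and geometric means and Mertens' estimate give
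\[\sum_{\Omega_i}|c_L|\geq\sum_{\zeta\text{ primitive}}|c_{g(\cdot,x)}(\zeta)|\geq\frac{\varphi(a)}a\gg\frac1{\log(2j)}.\]
Summing over $i$ proves the first bound.

For the second, note that $g$ is non-zero on at most $u=n\E|L|$ classes modulo $n$. Write $n=a'b'$, where $a'$ is the part composed of primes that lie in $\Pi$ or are at most $2u$. For each primitive $a'$th root $\zeta$, the map $\zeta'\mapsto c_g(\zeta\zeta')$ is the Fourier transform of a non-zero function on $\Z/b'\Z$ with at most $u$ points in its support.

Meshulam \cite{Me} proved that if a non-zero function on $\Z/b'\Z$ has support of size $l$, and $d_1\leq l\leq d_2$ are consecutive divisors of $b'$, then its rank is at least $b'(d_1+d_2-l)/d_1d_2$. If $b'>1$ then here $d_1=1$ and $d_2>2l$. So in any case the rank is at least $b'/2$. All the roots $\zeta\zeta'$ lie in $\Omega_i$. Hence $\rk L\geq\varphi(a')b'/2$, and Mertens' estimate finishes the proof.
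\end{proof}

\begin{lemma}\label{lem-pieces}
Let $n_1,\dots,n_j\leq Q$ be divisors of $q$, and let $B\geq1$. Suppose that $g:G\to\Z$ is a sum of complex functions of periods $n_1,\dots,n_j$, and that $\E|g|\leq B/Q$. Then $g=\sum g_i$, where $g_i$ is integer-valued with period $n_i$, and
\[Q\sum_i\E|g_i|\leq B^2\exp(O(j^{2/3}\log2j)).\]
\end{lemma}
\begin{proof}
Since $\prod_i(1-\sub_{n_i})g=0$, we may take
\[g_i=\sub_{n_i}\prod_{l<i}(1-\sub_{n_l})g=\sum_h\gamma_{i,h}\sub_{n_i/h}g.\]
Here, with $h_l=n_i/\gcd(n_i,n_l)$, the coefficients are defined by the identity
\[\prod_{l<i}(1-1_{h_l\mid x})=\sum_h\gamma_{i,h}1_{h\mid x}.\]
Put $\sigma=\sum_{i,h}|\gamma_{i,h}|h^{-1/2}$ and $h_0=(4\sigma B)^2$, and choose $z$ at random. By \eqref{eq-subst}, the probability that some term with $h>h_0$ is non-zero is at most $B\sigma h_0^{-1/2}=\frac14$. The other terms contribute at most $B\sigma h_0^{1/2}=4\sigma^2B^2$ to the mean of $Q\sum\E|g_i|$. So some $z$ gives $Q\sum\E|g_i|\leq8\sigma^2B^2$.

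It remains to bound $\sigma$. Give a function $\sum\gamma_h1_{h\mid x}$ the norm $\sum|\gamma_h|h^{-1/2}$, and put $y=j^{2/3}$. Suppose first that no $h_l$ has a prime factor $p\leq y$. Multiplication by $1-1_{h_l\mid x}$ sends $1_{h\mid x}$ either to zero or to $1_{h\mid x}-1_{h'\mid x}$ with $h'\geq yh$. So the product has norm at most $(1+y^{-1/2})^j$.

In general, for each prime $p\leq y$, split the values of $v_p(x)$ into at most $j$ intervals on which all the conditions $v_p(x)\geq v_p(h_l)$ are constant. The indicator of each interval has norm at most $2$. Once an interval is chosen for every $p\leq y$, the product reduces to one of the first kind. The norm is multiplicative for functions involving disjoint sets of primes. Hence $\sigma\leq j(2j)^y(1+y^{-1/2})^j$, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-cyclic}]
Suppose that $\alpha=\E|f|$ is non-zero, and note that $\alpha\leq M$. The sum of $\Psi(k)/k$ over any geometric progression of ratio $2$ is $O(M)$. So Lemma~\ref{lem-rank} applies for some $k$ with $1/\alpha\leq k\leq e^{O(M)}/\alpha$. The resulting $L$ is non-zero, and $\E|L|\leq2\alpha$. Since $|c_s|\leq\E|s|$,
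\[\|L\|_A+\|s\|_A\leq\|f\|_A+2\rk L\cdot\E|s|\leq\|f\|_A+\tfrac1{50}.\]
As $\|L\|_A\geq1$, it follows that $\|s\|_A\leq\|f\|_A-\frac12\|L\|_A$.

By Lemma~\ref{lem-periods}, $L$ is a sum of $j\ll\|L\|_A\log M$ functions whose periods satisfy $n_i\alpha\leq e^{O(M)}\log(2+2n_i\alpha)$. Thus $n_i\leq e^{O(M)}/\alpha$. Since $j^{2/3}\log2j\ll M$, Lemma~\ref{lem-pieces} splits $L$ into $j$ functions of the required kind. Now repeat with $s$ in place of $f$. The norms of the successive functions $L$ sum to at most $2M$, so the process ends with $O(M\log M)$ functions in all.
\end{proof}

\section{The number of progressions}\label{sec-count}

We return to the decomposition in Proposition~\ref{prop-weak}. For $d\geq1$, put
\[\mathfrak M_d=\{\theta:T^{-3/4}\leq\|d\theta\|\leq T^{-1/2}\}.\]
We first check that each summand inherits the hypothesis on $f$ on these arcs.

\begin{lemma}\label{lem-mass}
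For $1\leq j\leq k$ we have $\int_{\mathfrak M_{d_j}}|\wh{g_j}|\ll K\log T$.
\end{lemma}
\begin{proof}
Either $|\wh{g_j}(\theta)|\geq2k|\wh{g_i}(\theta)|$ for all $i\notin\{0,j\}$, or this fails for some $i$. In both cases
\[|\wh{g_j}|\leq2|\wh f|+2|\wh{g_0}|+2k\sum_{i\neq0,j}\min(|\wh{g_i}|,|\wh{g_j}|).\]
The first two terms contribute $O(K\log T)$.

For coprime $a$ and $b$, counting pairs of intersecting arcs gives
\[\meas\{\|a\theta\|\leq u,\ \|b\theta\|\leq u'\}\ll\min(u/a,u'/b)+uu'.\]
We have $|\wh{g_i}(\theta)|\leq J_i/\|d_i\theta\|$. Together with Proposition~\ref{prop-weak}(2), this yields
\[\meas\{\min(|\wh{g_i}|,|\wh{g_j}|)>s\}\ll\frac1{k^3s}+\frac{J^2}{s^2}.\]
The set $\mathfrak M_{d_j}$ has measure at most $2T^{-1/2}$, and $|\wh{g_j}|\leq T$ on it. Use the first fact for $s\leq T^{1/4}$ and the displayed bound for $T^{1/4}\leq s\leq T$. Each minimum then has integral $O(k^{-3}\log T)$ over $\mathfrak M_{d_j}$.
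\end{proof}

\begin{proposition}\label{prop-one}
Let $8\leq J\leq\exp(K^{O(1)})$. Suppose that $g:\Z\to\Z$ is finitely supported, with $\|\Delta_dg\|_1\leq J$ and $\int_{\mathfrak M_d}|\wh g|\ll K\log T$. Then there is a signed sum $g^*$ of $e^{O(K)}$ progressions, each with at most $2\|g^*\|_1+1$ terms, such that $\|g-g^*\|_1\leq T^{3/4}$.
\end{proposition}
\begin{proof}
Write $b=\Delta_dg$, and call the points of its support \emph{jumps}. We may take $J$ to be an integer.

\emph{Step 1: detecting the jumps.} By averaging, choose an integer $\ell_0\in[T^{0.55},T^{0.6}]$ such that $|\wh g|$ has integral $O(K\log J)$ over the set where $1/J^4\ell_0\leq\|d\theta\|\leq J/\ell_0$. Let $F_\ell$ be the Fej\'er measure on $d\Z$, given by $F_\ell(id)=\max(\ell-|i|,0)/\ell^2$. Put
\[w=F_{\ell_0}*(\delta_0-F_{J^3\ell_0})*g,\qquad Z=\{n:|w(n)|\geq\tfrac14\},\qquad X_0=d\ell_0.\]
We have $|\wh g(\theta)|\leq J/\|d\theta\|$, as well as $\wh{F_\ell}(\theta)\ll(\ell\|d\theta\|)^{-2}$ and $1-\wh{F_\ell}(\theta)\ll(\ell\|d\theta\|)^2$. These give $\|\wh w\|_1\ll K\log J$. Also $\|(\delta_0-F_{J^3\ell_0})*g\|_1\leq J^4\ell_0$. Hence $|\wh w|\leq J^4\Omega$, where $\Omega=\ell_0\wh{F_{\ell_0}}$ is a probability density whose frequencies lie in $(-X_0,X_0)$.

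In each class modulo $d$, split the jumps into maximal chains with consecutive gaps at most $4X_0$. Consider a chain on which $b$ has non-zero sum. Let $n_-$ be the point $2X_0$ to its left, and $n_+$ the point $2X_0$ to its right. Then $F_{\ell_0}*g(n_\pm)=g(n_\pm)$, and these two integers differ. The values of $F_{\ell_0}*F_{J^3\ell_0}*g$ at $n_\pm$ differ by at most $4J\ell_0\cdot J/J^3\ell_0\leq\frac12$. So one of $n_\pm$ lies in $Z$.

Move the sum of $b$ on each such chain to that point, and delete the other chains. This gives a function $b'$ supported on $Z$, with $\|b'\|_1\leq J$. It is obtained from $b$ by moving each unit of mass at most $4JX_0$ within its class modulo $d$.

\emph{Step 2: $Z$ has small dimension.} Take a maximal set $\{z_1,\dots,z_D\}\subseteq Z$ such that $|\sum\epsilon_iz_i|\geq X_0$ for every non-zero $\epsilon\in\{-1,0,1\}^D$. Put $S(\theta)=\sum_i\operatorname{sgn}w(z_i)\,e(z_i\theta)$. Every Riesz product on the frequencies $z_i$ has integral $1$ against $\Omega$. As in the proof of Rudin's inequality, the bound $e^{\lambda x}\leq\cosh\lambda+x\sinh\lambda$ for $|x|\leq1$ therefore gives
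\[\int e^{\lambda\Re(\zeta S)}\Omega\leq e^{\lambda^2D/2}\qquad(|\zeta|=1,\ \lambda>0).\]
So the set $\{|S|\geq u\}$ has $\Omega$-measure at most $4e^{-u^2/4D}$, and
\[\frac D4\leq\int|\wh w||S|\leq u\|\wh w\|_1+4DJ^4e^{-u^2/4D}.\]
Taking $u=10(D\log J)^{1/2}$ shows that $D\leq K^{O(1)}$.

Write $z=(z_1,\dots,z_D)$; if $D=0$, take $D=1$ and $z=0$ instead. By maximality, for each $n\in Z$ there is $v(n)\in\{-1,0,1\}^D$ with $|n-v(n)\cdot z|\leq X_0$.

\emph{Step 3: a gap between scales.} Put
\[H=(JD)^2,\qquad\Lambda=J(3DH)^{D+1},\qquad\mathcal V=\{v\in\Z^D:\|v\|_\infty\leq H\}.\]
Suppose that $l$ of the non-zero values $|v\cdot z|$, $v\in\mathcal V$, increase by factors of at least $2$. Their subset sums are distinct, so $2^l\leq(2lH+1)^D$ and $l\leq K^{O(1)}$. Thus $K^{O(1)}$ intervals of the form $[x,2x]$ contain all the non-zero values.

Since $\log\Lambda\leq K^{O(1)}$, we can choose a power of two $\ell\in[T^{0.65},T^{0.7}]$ with the following two properties, where $X=d\ell$.
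\begin{itemize}
\item No value $|v\cdot z|$ with $v\in\mathcal V$ lies in $[X/\Lambda,X\Lambda]$.
\item The integral of $|\wh g|$ over $1/\ell\leq\|d\theta\|\leq2/\ell$ is $O(K)$.
\end{itemize}
Call $v\in\mathcal V$ \emph{small} if $|v\cdot z|<X/\Lambda$. By Cramer's rule, any $v\in\mathcal V$ in the rational span of the small vectors has $|v\cdot z|\leq D\cdot D!\,H^DX/\Lambda<X\Lambda$, and so is itself small. Hence there is $a\in\Z^D$ such that, for $v\in\mathcal V$, we have $v\cdot a=0$ exactly when $v$ is small.

\emph{Step 4: a cyclic model.} Let $p$ be a prime that is sufficiently large in terms of everything chosen so far. Define a function on the cyclic group $\Z/d\Z\times\Z/p\Z$ by
\[b^*(x,x')=\sum_{\substack{n\in Z,\ n\equiv x\ (d)\\v(n)\cdot a\equiv x'\ (p)}}b'(n).\]
We claim that $\|b^*\|_A\ll K$. For $r\in\Z/d\Z$ and $\phi\in(\R/\Z)^D$, put
\[\Psi_r(\phi)=\Big|\sum_{n\in Z}b'(n)e(-rn/d-v(n)\cdot\phi)\Big|.\]
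Let $r$, $r'$ and $\xi$ be uniform on $\Z/d\Z$, $\Z/p\Z$ and $[1/X,2/X]$ respectively. Then $\|b^*\|_A=\E_{r,r'}\Psi_r(r'a/p)$.

At the points $\theta=r/d+\xi$ we have $|\wh b|\ll|\wh g|/\ell$, and these points fill a set of measure $1/\ell$. So $\E_{r,\xi}|\wh b(r/d+\xi)|\ll K$ by the choice of $\ell$. Steps 1 and 2 show that $\Psi_r(\xi z)$ differs from $|\wh b(r/d+\xi)|$ by $O(J^2\ell_0/\ell)=O(1)$. Therefore $\E_{r,\xi}\Psi_r(\xi z)\ll K$.

The function $\Psi_r$ is $O(J)$-Lipschitz in each coordinate. So it is uniformly within $O(JD(\log H)/H)=O(1)$ of its Fej\'er mean of degree $H$, whose coefficients are at most $J$. For $v\in\mathcal V$ we have
\[\E_\xi e(\xi v\cdot z)=1_{v\text{ small}}+O(1/\Lambda),\qquad\E_{r'}e(r'v\cdot a/p)=1_{v\text{ small}}.\]
Since $J|\mathcal V|\leq\Lambda$, the two averages of $\Psi_r$ differ by $O(1)$. This proves the claim.

\emph{Step 5: the progressions.} By Theorem~\ref{th-cyclic}, $b^*=\sum_{i\leq j}h_i$ with $j\ll K\log K$. Here $h_i$ is integer-valued, has period $n_i\mid dp$, and satisfies $n_i\E|h_i|\leq e^{O(K)}$. If $p\mid n_i$, then $h_i(\cdot,x')\neq0$ for at most $e^{O(K)}$ values of $x'$. If $p\nmid n_i$, then $h_i$ is independent of $x'$. As $p$ is large, the sum of the functions of the second kind vanishes for some $x'$, and hence for all $x'$. We discard them.

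Group the points of $Z$ according to the value of $v(n)\cdot a$. Two points in the same group are within $X$ of each other, and points in different groups are more than $X$ apart. The slice $b^*(\cdot,x')$ belonging to a group is non-zero for at most $e^{O(K)}$ groups. Choose representatives $y_1<y_2<\cdots$ of those groups, let $b_1,b_2,\dots$ be the corresponding slices, and put
\[g^*(x)=\sum_\kappa b_\kappa(x\bmod d)1_{x\geq y_\kappa}.\]
We have $g(x)=\sum b(n)$, the sum being over $n\leq x$ with $n\equiv x\pmod d$. It follows that
\[\|g-g^*\|_1\leq4J^2\ell_0+J(\ell+1)\leq T^{3/4}.\]
In particular $g^*$ has finite support.

On $[y_\kappa,y_{\kappa+1})$, the function $g^*$ equals the periodic function $B_\kappa=b_1+\dots+b_\kappa$. Summing slices of the $h_i$, we find that $B_\kappa=\sum_{i\leq j}h_{i,\kappa}$. Here $h_{i,\kappa}$ is integer-valued, has period $n_i'=n_i/p$, and satisfies $n_i'\E|h_{i,\kappa}|\leq e^{O(K)}$.

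Suppose that $\alpha=\E|B_\kappa|$ is non-zero. Each $h_{i,\kappa}$ with $n_i'>1/\alpha$ is a signed sum of $e^{O(K)}$ residue classes of modulus greater than $1/\alpha$. The sum of the remaining $h_{i,\kappa}$ therefore has mean modulus at most $e^{O(K)}\alpha$. Apply Lemma~\ref{lem-pieces} to this sum with $Q=1/\alpha$, and replace each period by a multiple in $[1/\alpha,2/\alpha]$. We conclude that $B_\kappa$ is a signed sum of $e^{O(K)}$ residue classes, all of modulus at least $1/\alpha$.

Since $y_{\kappa+1}-y_\kappa\geq d$, each of these classes meets $[y_\kappa,y_{\kappa+1})$ in a progression with at most $\alpha(y_{\kappa+1}-y_\kappa)+1\leq2\|g^*\|_1+1$ terms. Summing over $\kappa$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-main}]
We may assume that $\|f\|_1>T$, since otherwise the empty sum will do. By Lemma~\ref{lem-mass}, Proposition~\ref{prop-one} applies to each of the functions $g_1,\dots,g_k$ of Proposition~\ref{prop-weak}. The sum of the resulting approximations uses $ke^{O(K)}=e^{O(K)}$ progressions, and its error is at most $kT^{3/4}+T^{1/4}\leq T$. By Proposition~\ref{prop-weak}(3), each progression has $O(\|f\|_1)$ terms. Cut each into $O(1)$ pieces with at most $\|f\|_1$ terms.
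\end{proof}

\section{Speculations about the full range}

For fixed $\delta$, the bound $e^{O(K)}$ in Theorem~\ref{th-set} is trivial when $K\geq\log N$. In the range $(\log N)^c<K<\log N$ we have not proved it, and we obtain only $\exp(K^{O(1)})$. The polynomial losses arise in Lemmas~\ref{lem-cover} and~\ref{lem-classes}, and again in Steps 2 and 3 of Proposition~\ref{prop-one}. We expect that the restriction is unnecessary.

\begin{conjecture}
Theorem~\ref{th-main} holds whenever $\log T\geq K\geq2$.
\end{conjecture}

This would improve Corollary~\ref{cor-exact} to $\exp(O(\sqrt M))$. The set $A_0$ of the introduction, with $s=L$, shows that no better bound is possible there.

The sets that need exponentially many progressions can still have large energy, so Corollary~\ref{cor-energy} may be far from the truth.

\begin{question}
Does $\|\wh{1_A}\|_1\leq K\log|A|$ imply that $\omega[A]\gg K^{-O(1)}$?
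\end{question}

A union of about $K$ progressions of equal length, with unrelated differences, shows that the exponent would have to be at least $2$.

\end{document}
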